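\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
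\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fV}{\mathfrak V}
\newcommand{\Mbar}{\overline M}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\Shom}{\mathcal Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{Sections of a singular target have a canonical virtual class}
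\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a canonical virtual class on moduli stacks of sections over curves, with no condition on the singularities of the target. It defines Gromov--Witten invariants of every complex projective variety, and these are constant in locally trivial families. It also gives a quasimap theory without the local complete intersection hypothesis, for which we prove the wall-crossing formula in all genera.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}\label{sec:overview}
Fix a smooth algebraic stack $\cM$ of pure dimension over $\CC$, a family of twisted curves $p:\cC\to\cM$, and a flat, separated, schematic morphism $\cZ\to\cC$ of finite type whose fibers have pure dimension $r$. The sections of $\cZ$ over the fibers of $p$ form an algebraic stack $\Sec_\cM(\cZ/\cC)$ \cite{HR19}, and Webb \cite{Web22} equipped this stack with a canonical obstruction theory. The purpose of an obstruction theory is to produce a virtual class, but the construction of \cite{BF97} needs it to be perfect. This generally fails once the sections meet points where $\cZ\to\cC$ is not a local complete intersection (lci). We show that a virtual class exists regardless.

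Let $T=\Shom(\Omega_{\cZ/\cC},\OO_\cZ)$ be the tangent sheaf and let $\cZ^{\sm}$ be the smooth locus of $\cZ\to\cC$. Let $\cS\subset\Sec_\cM(\cZ/\cC)$ be an open substack that is a \emph{quasi-projective quotient}, meaning the quotient of a quasi-projective scheme by a linearized action of a linear algebraic group. Write $\cS^{\sm}\subset\cS$ for the open locus of sections that land in $\cZ^{\sm}$.

\begin{theorem}\label{thm:main}
There is a canonical class $[\cS]^{\vir}\in A_*(\cS)$ with the following properties.
\begin{enumerate}
\item It is compatible with open restriction, smooth base change, and products.
\item Its restriction to $\cS^{\sm}$ is the Behrend--Fantechi class of the canonical obstruction theory.
\item If $H^1(C,f^*T)=0$ for every section $(C,f)$ in $\cS$, then it is the fundamental class of the closure of $\cS^{\sm}$.
\item It is preserved by equisingular deformations (Proposition \ref{prop:divisor}). For a locally constant target it is also preserved by degenerations of the curve, provided that each section meets the singular locus only at finitely many smooth, non-stacky points (Proposition \ref{prop:basechange}).
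\end{enumerate}
\end{theorem}

The dimension of the class is computed in Proposition \ref{prop:dimension}. A constant target gives the following.

\begin{corollary}\label{cor:gw}
For every complex projective variety $X$, the stack of stable maps $\Mbar_{g,n}(X,\beta)$ has a canonical virtual class extending the usual class of $\Mbar_{g,n}(X^{\sm},\beta)$. If $X$ is normal and $\QQ$-Gorenstein, this class has dimension $(\dim X-3)(1-g)-K_X\cdot\beta+n$. If $\cX\subset\PP^N\times B$ is a locally trivial family over a smooth connected curve and $\gamma_i\in H^*(\cX,\QQ)$, then the degree $d$ invariants
\[
\int_{[\Mbar_{g,n}(X_t,d)]^{\vir}}\ \prod_{i=1}^n\psi_i^{a_i}\,\ev_i^*\gamma_i
\]
are independent of $t\in B$.
\end{corollary}

\subsection{Discussion of Theorem \ref{thm:main}}
We do not look for a better obstruction theory. Instead, we remove a few fibers of $\cZ\to\cC$ and glue them back along the formal flows of vector fields with poles. This deforms the target over a formal base with coordinates $b_1,\dots,b_m$ and leaves its singularities unchanged. With enough vector fields, all obstructions that come from $H^1(C,f^*T)$ disappear. The deformed moduli space may still be very singular, but further deformations only multiply it by a smooth formal factor (Lemma \ref{lem:enlarge}). We keep the components whose generic section avoids the singular locus, and we specialize them to the normal cone of $\{b=0\}$. The resulting cycles descend to the coherent sheaf $R^1p_*f^*T$, and $[\cS]^{\vir}$ is their intersection with the zero section. Thus the class is a virtual closure of $\cS^{\sm}$. Taking the closure after deforming the target is what gives property (4).

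Several ideas here have precedents. The deformations are an algebraic form of the inhomogeneous terms of Ruan and Tian \cite{RT97}, and Pardon \cite{Par23} reglues complex manifolds to achieve transversality. Cones in an obstruction sheaf appear in \cite{LT98}, and the selection of main components recalls the reduced invariants of \cite{VZ08}. The smooth factor is a relative of the theorem of Grinberg, Kazhdan and Drinfeld on formal arcs \cite{GK00,Dri18}. Our argument for it is first-order deformation theory followed by a lemma of Zariski, so it also applies to sections with components inside the singular locus.

The restriction to equisingular deformations cannot be dropped.

\begin{example}\label{ex:cone}
The tangent sheaf of the quadric cone $X\subset\PP^3$ is globally generated. By property (3), the genus zero invariant of degree $4$ with $7$ point conditions counts the rational quartics that miss the vertex. There are $10$ of these, whereas a smooth quadric has $1+12+1$ rational quartics through $7$ general points. So no class with property (3) is invariant under all flat deformations. This also shows that, for a singular lci target, our class can differ from the Behrend--Fantechi class, which counts curves on a smoothing.
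\end{example}

\subsection{Quasimaps to arbitrary affine quotients}\label{sec:intro-qmap}
Let a reductive group $G$ act on an affine variety $W$, and let $\theta$ be a character. Assume that $W^{ss}(\theta)=W^s(\theta)$ is nonempty and smooth, that $G$ acts freely on it, and that $X=W^s/G$ is projective. After replacing $\theta$ by a multiple, the semi-invariants of weight $\theta$ embed $X$ in $\PP^N$ and have the unstable locus as their common zeros. They define a map $[W/G]\to[Y/\Gm]$, where $Y\subset\bA^{N+1}$ is the cone over $X$. Every smooth projective variety arises in this way, with $W=Y$.

Marian, Oprea and Pandharipande \cite{MOP11} introduced the proper stack $Q_{g,n}(Y,d)$ of stable quotients to $X$ and asked when it has a virtual class. Ciocan-Fontanine, Kim and Maulik \cite{CKM14} constructed the stack $Q_{g,n}(W,d)$ of stable quasimaps for every $W$. They proved that its natural obstruction theory is perfect for lci $W$, and observed that perfection fails for worse singularities. For $W=Y$ this confines the theory to complete intersections in $\PP^N$. In the lci case, the comparison with stable maps was conjectured by Ciocan-Fontanine and Kim, proved for projective complete intersections in \cite{CFK20} (see also \cite{CJR17}), and proved in general by Zhou \cite{Zho22}. The next theorem needs no lci hypothesis. Let $\iota:Q_{g,n}(W,d)\to Q_{g,n}(Y,d)$ be the natural map.

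\begin{theorem}\label{thm:qmap}
Let $W$ have arbitrary singularities outside $W^s$, and suppose $2g-2+n\ge0$ and $2g-2+n+d>0$. The stacks $Q_{g,n}(W,d)$ have canonical virtual classes that satisfy the gluing axiom (Proposition \ref{prop:gluing}). In $A_*(Q_{g,n}(Y,d))_\QQ$ we have
\[
\iota_*[Q_{g,n}(W,d)]^{\vir}=\sum_{k\ge0}\frac1{k!}\sum_{\substack{d_0+\dots+d_k=d\\ d_1,\dots,d_k>0}}
b_*\Big(\prod_{a=1}^k\ev_{n+a}^*\mu_{d_a}(-\psi_{n+a})\cap[\Mbar_{g,n+k}(X,d_0)]^{\vir}\Big).
\]
Here $\mu_e(z)\in A^*(X)_\QQ[z]$ is defined in \eqref{eq:mu} and is independent of $g$, $n$ and $d$. The map $b$ turns the marking $n+a$ into a base point of length $d_a$ and contracts all rational tails to base points.
\end{theorem}

The evaluation maps to $X$ are defined on $Q_{g,n}(Y,d)$, so the formula applies with arbitrary cohomological insertions. For $X=\PP^N$, the following consequence is \cite[Thm~3]{MOP11}.

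\begin{corollary}\label{cor:fano}
Let $X\subset\PP^N$ be any smooth projective variety with $\omega_X\simeq\OO_X(-\nu)$ and $\nu\ge2$. The contraction $\Mbar_{g,n}(X,d)\to Q_{g,n}(Y,d)$ sends the virtual class to the virtual class.
\end{corollary}

Zhou's proof uses virtual localization on a master space, which requires a perfect obstruction theory. We use the gluing axiom together with an identity that holds for \emph{every} Chow class on the Artin stack of semistable quasimaps (Proposition \ref{prop:identity}). Stephens \cite{Ste26} also studies that stack as a substitute for the master space.

\subsection{Contents of the paper}
Section \ref{sec:construction} constructs the virtual class. Section \ref{sec:properties} establishes its properties and proves Theorem \ref{thm:main} and Corollary \ref{cor:gw}. Section \ref{sec:qmap} proves Theorem \ref{thm:qmap} and Corollary \ref{cor:fano}. The linear algebra needed to glue local cycles is used twice, and we isolate it in Appendix \ref{app:descent}.

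\subsection{The hypotheses}
Characteristic zero is essential to the argument, since we exponentiate derivations. The quotient hypothesis on $\cS$ serves to write coherent sheaves as quotients of vector bundles \cite{Tho87}. We prove no gluing formula at nodes that map to singular points. In particular, we do not claim that the invariants in Corollary \ref{cor:gw} form a cohomological field theory when $X$ is singular.

\subsection{Conventions and notation}\leavevmode

\smallskip\noindent\textit{Stacks and curves.}
Algebraic stacks are quasi-separated and locally of finite type over $\CC$. Twisted curves are as in \cite{AV02}, except that they may be disconnected. Universal sections are denoted $f$, and we set $\Ob=R^1p_*f^*T$. Since $R^2p_*=0$, the functor $R^1p_*$ is right exact and commutes with pullback.

\smallskip\noindent\textit{The Jacobian ideal.}
Let $\cJ\subset\OO_\cZ$ be the $r$th Fitting ideal of $\Omega=\Omega_{\cZ/\cC}$. Its zero locus is $\cZ\setminus\cZ^{\sm}$. Fitting ideals are functorial, so $\cJ$ is stable under every local vector field on $\cZ$ that lifts a vector field on $\cC$.

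\smallskip\noindent\textit{Cycles.}
Chow groups are those of \cite{Vis89,EG98,Kre99b}, with rational coefficients in Section \ref{sec:qmap}. We write $Z_*$ for the group of cycles and $W_*$ for the direct sum of the groups $\CC(E)^*$ over all integral closed substacks $E$. Both satisfy smooth descent.

\section{Construction of the virtual class}\label{sec:construction}

\subsection{Charts}
Let $M\to\cM$ be a smooth morphism from an affine scheme of pure dimension, and let $Z\to C\to M$ be the pullback of $\cZ\to\cC\to\cM$.

\begin{construction}\label{const:perturb}
A \emph{perturbation} over $M$ consists of the following data.
\begin{itemize}
\item Disjoint sections $P_1,\dots,P_l$ of $C\to M$ in the smooth, non-stacky locus. Let $Z^*\subset Z$ be the preimage of the complement of their union.
\item For each $i$, an open subscheme $U_i\subset Z$ that does not meet $Z|_{P_{i'}}$ for $i'\ne i$.
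\item Vector fields $\xi_1,\dots,\xi_m$, where $\xi_j\in\Gamma(U_{i(j)}\cap Z^*,T)$ for some index $i(j)$.
\end{itemize}
Put $B_k=\Spec\CC[b_1,\dots,b_m]/(b)^{k+1}$. Define $Z_k$ by attaching each $U_i\times B_k$ to $Z^*\times B_k$ along the automorphism
\[
\exp\Big(\sum_{i(j)=i}b_j\xi_j\Big)\quad\text{of}\quad(U_i\cap Z^*)\times B_k .
\]
Then $Z_0$ is open in $Z$, and the $Z_k\to C\times B_k$ form a locally trivial formal deformation $\hat Z$ of $Z_0$ over $\hat B=\Spf\CC[[b]]$.

The algebraic spaces $S_k=\Sec_{M\times B_k}(Z_k/C\times B_k)$ satisfy $S_{k+1}\times_{B_{k+1}}B_k=S_k$. An \'etale morphism $S=\Spec A\to S_0$ therefore lifts uniquely to \'etale morphisms $\Spec R_k\to S_k$. Set $R=\varprojlim R_k$, so that $R/(b)=A$.
\end{construction}

The ring $R$ is a quotient of a ring $\CC[x_1,\dots,x_s][[b]]$, which is regular and whose maximal ideals all have height $s+m$. Hence dimensions and cycles behave on $\Spec R$ as they do on a scheme of finite type.

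Let $\hat C$ be the $b$-adic completion of $C_R$ and let $f:\hat C\to\hat Z$ be the universal section. The gluing automorphisms act on $\Omega$, $T$ and $\cJ$, so these sheaves extend to $\hat Z$. By Grothendieck's existence theorem \cite[App~A]{AV02}, we may regard $f^*\Omega$, $f^*T$ and the ideal $f^{-1}\cJ$ as coherent sheaves on $C_R$, with the same cohomology as on $\hat C$.

The local lifts of $\partial/\partial b_j$ to $\OO_C$-linear vector fields on $\hat Z$ form a $T$-torsor. Pulling back these $m$ torsors by $f$ defines a linear map
\[
\kappa:R^m\longrightarrow H^1(C_R,f^*T).
\]
Modulo $b$ it is the map $A^m\to\Gamma(S,\Ob)$ that sends the $j$th basis vector $\mathbf e_j$ to the \v Cech class of $f^*\xi_j$.

\begin{definition}
A \emph{chart} is a perturbation together with an affine \'etale $S\to S_0$ for which $\kappa$ is surjective. By Nakayama's lemma, surjectivity can be checked modulo $b$.
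\end{definition}

We use two operations on charts. A \emph{base change} pulls the perturbation back along a smooth map $M'\to M$ and replaces $S$ by an affine scheme \'etale over $S\times_MM'$. An \emph{enlargement} keeps $M$ and $S$, and adds vector fields at old or new sections $P_i$. Shrinking $U_i$ to a smaller neighborhood of $f(P_i\times_MS)$ does not change $R$, and we do this without comment.

\begin{lemma}\label{lem:exist}
Let $x=(C_x,f)$ be a $\CC$-point of $\Sec_\cM(\cZ/\cC)$. Choose a finite set of smooth, non-stacky points of $C_x$ that meets every irreducible component. Then $x$ lies in a chart whose sections $P_i$ pass through these points, and whose $U_i$ are as small as we wish.
\end{lemma}
\begin{proof}
Locally on $\cM$ we can extend the points to disjoint sections $P_i$. Choose an affine neighborhood $U_i$ of each image point on which $P_i$ has an equation $w_i$. The complement of the chosen points in $C_x$ has affine coarse space, so $H^1(C_x,f^*T)$ is a quotient of the local cohomology at these points. It is therefore spanned by finitely many classes $w_i^{-a}f^*\xi$ with $\xi\in\Gamma(U_i,T)$. Take the $\xi_j$ to be the corresponding fields $w_i^{-a}\xi$. Then $\kappa$ is surjective near $x$.
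\end{proof}

\subsection{Derivations of a chart}
Fix a chart, and define
\[
\fs=\ker\big(R\to\Gamma(\OO_{C_R}/f^{-1}\cJ)\big).
\]
Since $C_R\to\Spec R$ is proper, $V(\fs)$ is the image of $V(f^{-1}\cJ)$. It is the locus of perturbed sections that meet the singular locus, and as a set it commutes with base change.

\begin{definition}\label{def:equising}
A vector field $\partial$ on $M$ is \emph{equisingular} for the chart if there is an open substack $C^\circ\subset C$ such that
\begin{enumerate}
\item the sections parametrized by $S$ land in $Z^{\sm}$ over the complement of $C^\circ$, and
\item $\partial$ lifts to a vector field $\partial_C$ on $C^\circ$, which in turn lifts \'etale locally to $Z|_{C^\circ}$.
\end{enumerate}
\end{definition}

This condition involves only $M$ and $S$. The zero field satisfies it, with $C^\circ=C$ and $\partial_C=0$.

\begin{lemma}\label{lem:derivation}
Let $\partial$ be equisingular. There is a class $o\in H^1(C_R,f^*T)$, which can be taken to be zero if $\partial=0$, with the following property. For every $a\in R^m$ with $\kappa(a)+o=0$, there is a derivation $\delta$ of $R$ extending $\partial$ such that $\delta(b)=a$ and $\delta(\fs)\subset\fs$.
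\end{lemma}
\begin{proof}
The pair $(1+\epsilon\partial,\,b+\epsilon a)$ defines a map $\Spf R[\epsilon]\to M\times\hat B$, where $\epsilon^2=0$. Let $\hat Z'\to\hat C'$ be the pullback family. Over $C^\circ$, the field $\partial_C$ identifies $\hat C'$ with $\hat C[\epsilon]$. Choose local lifts $\eta$ of $\partial_C$ and $\eta_j$ of $\partial/\partial b_j$ to $\hat Z$, and a local section $v$ of $f^*T$. Then
\begin{equation}\label{eq:extension}
f'^*(h)=f^*h+\epsilon\Big(f^*(\eta h)+\sum_ja_jf^*(\eta_jh)+v(h)\Big)
\end{equation}
defines a local section $f'$ of $\hat Z'$ that extends $f$. A change of $\eta$ or $\eta_j$ can be absorbed into $v$. Modulo such changes, the choices form an $f^*T$-torsor over $C^\circ$.

Where $f$ lands in the smooth locus, this torsor is the torsor of all extensions of $f$. The two therefore glue to an $f^*T$-torsor on $\hat C$. Its class is $o+\kappa(a)$, where $o$ is its class for $a=0$. If the class vanishes, we get a global extension $f'$ that is locally of the form \eqref{eq:extension} over $C^\circ$. It is classified by a homomorphism $1+\epsilon\delta:R\to R[\epsilon]$, where $\delta$ extends $\partial$ and $\delta(b)=a$.

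The ideal $\cJ$ is stable under $\eta$, $\eta_j$ and $T$. So \eqref{eq:extension} gives $f'^{-1}\cJ\subset(f^{-1}\cJ)[\epsilon]$ over $C^\circ$. If $x\in\fs$, then $x+\epsilon\delta(x)$ lies in $f'^{-1}\cJ$, and hence $\delta(x)\in f^{-1}\cJ$ over $C^\circ$. At all other points $f^{-1}\cJ$ is the unit ideal.
\end{proof}

We integrate these derivations with Zariski's lemma; see \cite[\S30]{Mat86}.

\begin{lemma}\label{lem:zariski}
Let $\delta$ be a derivation of a Noetherian $\QQ$-algebra $R$. Suppose that $\delta(t)=1$ and that $R$ is $t$-adically complete. Then $\sigma=\sum_k(-t)^k\delta^k/k!$ induces a ring section $R/t\to R$, and this section identifies $R$ with $(R/t)[[t]]$. Every $\delta$-stable ideal is extended from $R/t$.
\end{lemma}
\begin{proof}
The Leibniz rule shows that $\sigma$ is a ring homomorphism. It kills $t$ and is the identity modulo $t$. Taylor's formula $x=\sum_k\sigma(\delta^kx)\,t^k/k!$ gives the remaining claims.
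\end{proof}

\subsection{Main components}
Call a minimal prime $\fp\subset R$ \emph{main} if it does not contain $\fs$.

Cover $\hat C$ by finitely many affine \'etale formal schemes $\Spf O_\alpha$, each mapping into an affine \'etale chart of one of the pieces $Z^*$, $U_i$. Then $f$ is given by morphisms $\Spec O_\alpha\to Z$, and the $\Spec O_\alpha$ form a flat cover of $C_R$. Away from $V(\fs)$ these morphisms land in $Z^{\sm}$. So for a main prime $\fp$, the sheaves $f^*\Omega$ and $f^*T$ are dual vector bundles of rank $r$ on $C_{R_\fp}$. Let $\chi(\fp)$ be the Euler characteristic of $f^*T$ on the fiber over $\fp$.

\begin{lemma}\label{lem:main-dim}
If $\fp$ is main, then $R_\fp$ is a field and $\dim R/\fp=\dim M+m+\chi(\fp)$.
\end{lemma}
\begin{proof}
For a finite $R$-module $N$, put $\Theta=\Der(\OO(M),N)\oplus N^m$ and $\cH=\Shom(f^*\Omega,\OO_{C_R}\otimes N)$. An element $\vartheta\in\Theta$ defines a map $\Spf(R\oplus N)\to M\times\hat B$. The derivations $R\to N$ that restrict to $\vartheta$ correspond to the extensions of $f$ to the pullback family.

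The obstruction to extending $f$ over $\Spec O_\alpha$ lies in $\Ext^1(Lf^*\LL_{Z/C},O_\alpha\otimes N)$. This finite $O_\alpha$-module is supported on $V(f^{-1}\cJ)$, so a power of $\fs$ kills it. When the local obstructions vanish, the global obstruction lies in $H^1(\cH)$. All these obstructions are functorial in $N$, hence linear in $\vartheta$. Localizing at $\fp$ gives an exact sequence
\[
0\to H^0(\cH)_\fp\to\Der(R,N)_\fp\to\Theta_\fp\to H^1(\cH)_\fp\to0 .
\]
The last map is onto because it restricts to $\kappa\otimes N$ on $N^m_\fp$. Therefore
\[
\len\Der(R,N)_\fp=(\dim M+m+\chi(\fp))\cdot\len N_\fp .
\]
It follows that the left exact functor $\Der(R,-)_\fp$ is exact. In particular, $\Der(R,R)_\fp$ surjects onto $\Der(R,R/\fp)_\fp$. Derivations of a Noetherian $\QQ$-algebra preserve its minimal primes \cite{Sei67}, so the restriction map
\[
\Der(R,R/\fp)_\fp\longrightarrow(\fp R_\fp/\fp^2R_\fp)^\vee
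\]
is zero. By the Jacobian criterion for $\CC[x][[b]]$ \cite[\S30]{Mat86}, this map is surjective and its kernel has dimension $\dim R/\fp$. Both assertions follow.
\end{proof}

For a quotient $D$ of $R$, write $\mathsf M_D=\Spec D[\lambda,b/\lambda]$ for the deformation to the normal cone. Its divisor $\{\lambda=0\}$ is the cone $\Spec\gr_bD\subset\bA^m_S$. Define the \emph{cone cycle} of the chart to be
\[
\fc=\sum_{\fp\ \text{main}}[\Spec\gr_b(R/\fp)]\ \in\ Z_*(\bA^m_S).
\]
If $D$ is equidimensional and generically reduced, then $[\Spec\gr_bD]$ is the sum of the corresponding cycles for the irreducible components of $\Spec D$ \cite[Lem~A.2.7]{Ful98}.

\begin{lemma}\label{lem:smooth-bc}
Under a base change of charts, the new cone cycle is the smooth pullback of the old one.
\end{lemma}
\begin{proof}
The map $R\to R'$ is smooth modulo each power of $b$, hence flat. So the main primes of $R'$ are the minimal primes of the rings $D\otimes_RR'$, where $D=R/\fp$ and $\fp$ is main. These rings are equidimensional and generically reduced by Lemma \ref{lem:main-dim}. Finally, $\gr_b(D\otimes_RR')=\gr_bD\otimes_AA'$.
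\end{proof}

Now consider an enlargement, with new parameters $b'$, ring $R'$, map $\kappa'$, ideal $\fs'$ and cycle $\fc'$. A \emph{retraction} is a linear map $\ell:A^{m+m'}\to A^m$ that is the identity on $A^m$ and commutes with the maps to $\Ob$.

\begin{lemma}\label{lem:enlarge}
For every retraction $\ell$ we have $\fc'=\ell^*\fc$. More precisely, if $m'=1$, there is an $\OO(M)$-algebra section $\sigma$ of $R'\to R'/(b')=R$ such that
\begin{enumerate}
\item $\sigma$ identifies $R'$ with $R[[b']]$,
\item the main primes of $R'$ are the ideals $\fp[[b']]$ with $\fp$ main, and
\item $\sigma(b)\equiv\ell(b,b')$ modulo $(b,b')^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A retraction is a composite of retractions that remove one variable each, so assume $m'=1$. Write $\ell(b,b')=b+a_0b'$ with $a_0\in A^m$. The vector $(-a_0,1)$ lies in the kernel of $\kappa'\otimes A$. Since $\kappa'$ is surjective, it lifts to the kernel of $\kappa'$. After dividing by a unit, the lift has the form $(-a,1)$.

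Lemma \ref{lem:derivation} gives an $\OO(M)$-linear derivation $\delta$ of $R'$ with $\delta(b')=1$, $\delta(b)=-a$ and $\delta(\fs')\subset\fs'$. Lemma \ref{lem:zariski} then gives (1) and (3). It also shows that $\fs'$ is extended from its image in $R$. This image has the same zero set as $\fs$, which gives (2).

The elements $\sigma(b),b'$ generate the ideal $(b,b')$. With respect to these generators, the associated graded ring of $(R/\fp)[[b']]$ is $(\gr_b R/\fp)[b']$. By (3), this says that $\fc'=\ell^*\fc$.
\end{proof}

\subsection{The virtual class}\label{sec:def}
Let $\cS\subset\Sec_\cM(\cZ/\cC)$ be an open substack of finite type, and let $V\to\Ob$ be a surjection from a vector bundle on $\cS$. By Lemmas \ref{lem:smooth-bc}, \ref{lem:enlarge} and \ref{lem:descent}, there is a unique cycle $\fc_V\in Z_*(V)$ with the following property: for every chart in $\cS$ and every surjection $\OO_S^m\to V|_S$ over $\Ob$, the pullback of $\fc_V$ is $\fc$. These cycles are compatible with pullback along surjections $V'\to V$ over $\Ob$.

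\begin{definition}
If $\cS$ is a quasi-projective quotient, we set $[\cS]^{\vir}=0_V^![\fc_V]$.
\end{definition}

A bundle $V$ exists by \cite{Tho87}. Given two choices $V_1$ and $V_2$, any bundle that surjects onto $V_1\times_{\Ob}V_2$ surjects onto both. Hence the class does not depend on $V$.

\section{Properties of the virtual class}\label{sec:properties}

\subsection{Smooth targets and the expected dimension}

\begin{proposition}\label{prop:BF}
If $\cS=\cS^{\sm}$, then $[\cS]^{\vir}$ is the Behrend--Fantechi class.
\end{proposition}
\begin{proof}
The canonical obstruction theory $E\to\LL_{\cS/\cM}$ has $E^\vee=Rp_*f^*T$. Represent $E^\vee$ by a complex of vector bundles $E_0\to E_1$ and take $V=E_1$. The intrinsic normal cone $\mathfrak C$ is a closed substack of $\mathfrak E=[E_1/E_0]$, and the Behrend--Fantechi class is $0_V^![V\times_{\mathfrak E}\mathfrak C]$. On a chart, $\kappa$ determines a smooth surjection $\bA^m_S\to\mathfrak E|_S$. We must show that $\fc$ is the fundamental cycle of $C'=\bA^m_S\times_{\mathfrak E}\mathfrak C$.

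First, $\Spf R$ is formally smooth over $M$. Indeed, for a small extension of Artin rings with kernel $J$, each lift of $b$ has an obstruction in $\Ob\otimes J$. Changing the lift by $a\in J^m$ changes the obstruction by $\kappa(a)$, so some lift is unobstructed. The relative dimension is $m+\chi$, where $\chi$ is the rank of $E$. After an \'etale localization, $\Spf R$ is therefore the completion along $S$ of a smooth $M$-scheme $\tilde S$. Since $\fs=R$, we have $\fc=[C_{S/\tilde S}]$.

Put $I=(b)\subset R$. The map $C_{S/\tilde S}\to\mathfrak C\subset\mathfrak E$ is induced by the composite $E|_S\to\LL_{S/M}\to I/I^2[1]$, an element of $\Ext^1(E|_S,I/I^2)=\Ob\otimes I/I^2$. By Step 3 of the proof of \cite[Thm~4.4.1]{Web22}, this element is the obstruction to extending $f|_S$ to a section of the \emph{unperturbed} target over $R/I^2$. The universal section of $Z_1$ provides such extensions on the pieces $Z^*$ and $U_i$, and they differ by $\sum b_jf^*\xi_j$. So the element is $\pm\sum\kappa(\mathbf e_j)\otimes b_j$.

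Up to a sign, which preserves cones, the inclusion $C_{S/\tilde S}\subset\bA^m_S$ thus factors through a closed immersion $C_{S/\tilde S}\to C'$ over $\mathfrak C|_S$. Both sides are smooth and surjective over $\mathfrak C|_S$ of relative dimension $m+\chi$, and the fibers of $C'$ are affine spaces. Hence they are equal.
\end{proof}

\begin{proposition}\label{prop:dimension}
Suppose that the curves are connected, non-stacky and of genus $g$. Let $K$ be a line bundle on $\cZ$ whose restriction to $\cZ^{\sm}$ is isomorphic to $(\det\Omega)^{\otimes j}$, with $j>0$. Assume that the fibers of $\cZ\to\cC$ are normal, or that each section in $\cS$ sends all but finitely many points to $\cZ^{\sm}$. Then on each connected component of $\cS$, the class $[\cS]^{\vir}$ has pure dimension
\[
\dim\cM+r(1-g)-\tfrac1j\deg f^*K .
\]
\end{proposition}
\begin{proof}
Work on a chart. In the second case, use Lemma \ref{lem:exist} to arrange that $U_i\subset Z^{\sm}$. For large $a$, the given isomorphism extends to a map $\cJ^a\otimes(\bigwedge^r\Omega)^{\otimes j}\to K$ on $Z$. The gluing automorphisms act on $K$ over the smooth locus. In the first case this action extends uniquely over the singular locus, which has depth at least two.

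In both cases, then, $K$ and the map above extend to $\hat Z$. So $f^*K$ is a line bundle on $C_R$, and on the fiber over a main prime $\fp$ it is isomorphic to $(\det f^*T)^{-j}$. Its degree is locally constant on $\Spec R$, so $\chi(\fp)=r(1-g)-\frac1j\deg f^*K$. Now apply Lemma \ref{lem:main-dim}.
\end{proof}

\subsection{Base change}
In this subsection $i:\cM'\to\cM$ is a finite unramified morphism of smooth stacks. The stack $\cS'=\cS\times_\cM\cM'$ is open in the moduli of sections of the pullback family, and primes denote the objects attached to that family.

\begin{proposition}\label{prop:divisor}
Let $t:\cM\to\bA^1$ be smooth and let $\cM'=t^{-1}(0)$. Let $\cS$ and $V$ be as in Section \ref{sec:def}. Suppose that $\cS$ is covered by charts having an equisingular vector field $\partial$ with $\partial t=1$. Then $V'=V|_{\cS'}$ surjects onto $\Ob'$, and $i^![\fc_V]=[\fc_{V'}]$. In particular, $i^![\cS]^{\vir}=[\cS']^{\vir}$ if $\cS$ is a quasi-projective quotient.
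\end{proposition}
\begin{proof}
We use only charts that have such a field $\partial$. This class is stable under base change. By Lemma \ref{lem:zariski}, the completion of $Z|_{C^\circ}\to C^\circ$ along $t=0$ is locally a trivial deformation. Hence $T$ restricts to $T'$ over $C^\circ$, as it does on $Z^{\sm}$. So $\Ob'=\Ob|_{\cS'}$, and each chart restricts to a chart of $\cS'$ with ring $R'=R/t$.

Since $\kappa$ is surjective, Lemma \ref{lem:derivation} gives a derivation $\delta$ of $R$ with $\delta(t)=1$ and $\delta(\fs)\subset\fs$. Minimal primes are $\delta$-stable, so none of them contains $t$. By Lemma \ref{lem:zariski}, the $t$-adic completion of $R$ is $R'[[t]]$. Its minimal primes not containing $\fs$ are the ideals $\fp'[[t]]$ with $\fp'$ main. Completion is flat and does not change $R/t$, so
\begin{equation}\label{eq:div}
\sum_{\fp\ \text{main}}\dv(t|_{R/\fp})=\sum_{\fp'\ \text{main}}[\Spec R'/\fp'] .
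\end{equation}

We now use the canonical rational equivalence of Vistoli and Kresch \cite{Vis89,Kre99a}. Let $D=R/\fp$ with $\fp$ main. For each prime divisor $E$ of $\mathsf M_D$, let $w_E\in\CC(E)^*$ be the tame symbol of $(t,\lambda)$ along $E$. It equals $t^{\ord_E\lambda}$ if $t$ does not vanish on $E$, and $\lambda^{-\ord_Et}$ if $\lambda$ does not vanish on $E$. The reciprocity law \cite[Tag~0EAX]{Stacks} states that $\sum_E\dv(w_E)=0$.

Let $w\in W_*(\bA^m_S)$ be the sum of the pairs $(E,w_E)$ with $E\subset\{\lambda=0\}$, over all main primes. The other divisors with a nontrivial symbol are the deformation spaces of the components of $D/t$. So reciprocity and \eqref{eq:div} give
\[
\dv(w)=\fc' .
\]

The elements $w$ are compatible with base change and with retractions. For a base change $R\to R_1$, the map $\mathsf M_{D\otimes R_1}\to\mathsf M_D$ is flat, and it is smooth over $\{\lambda=0\}$. For a one-variable enlargement, the section $\sigma$ of Lemma \ref{lem:enlarge} induces a map $\mathsf M_{D[[b']]}\to\mathsf M_D$. Modulo each power of $\lambda$ this is the projection from $\mathsf M_D\times\bA^1$, and modulo $\lambda$ it is $\ell$. Both maps preserve $t$ and $\lambda$. At the generic points of $\{\lambda=0\}$ they are flat, and the maximal ideal generates the maximal ideal. Hence they preserve tame symbols.

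By Lemma \ref{lem:descent}, the elements $w$ descend to $w_V\in W_*(V)$, and $\dv(w_V)=\fc_{V'}$. On a component of $\fc_V$ of multiplicity $k$ that is not contained in $V'$, the function $w_V$ is $t^k$. The divisors of these functions add up to a representative of $i^![\fc_V]$. The remaining terms of $w_V$ are supported on $V'$, so their divisors vanish in $A_*(V')$.
\end{proof}

\begin{situation}\label{sit:constant}
There is an open substack $\cC^\flat$ of the smooth, non-stacky locus of $\cC\to\cM$ over which $\cZ$ is \'etale locally a product with a fixed variety. Each section in $\cS$ leaves $\cZ^{\sm}$ at only finitely many points, and these lie in $\cC^\flat$.
\end{situation}

This situation is stable under any change of base, and so is the sheaf $f^*T$ on $\cC\times_\cM\cS$.

\begin{proposition}\label{prop:basechange}
In Situation \ref{sit:constant}, we have $i^![\cS]^{\vir}=[\cS']^{\vir}$ for every finite unramified morphism $i:\cM'\to\cM$ of smooth stacks.
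\end{proposition}
\begin{proof}
In Situation \ref{sit:constant}, every vector field is equisingular for a sufficiently small chart. To see this, take $C^\circ\subset C^\flat$ to be an affine neighborhood of the finitely many points where a given section leaves $Z^{\sm}$, and shrink $S$. A vector field on $M$ lifts to the smooth affine $M$-scheme $C^\circ$, and then locally to a product.

Let $t:\cM^+\to\bA^1$ be the deformation of $\cM$ to the normal bundle $N$ of $i$ \cite[\S5.1]{Kre99b}. It is smooth. Pull back the family, $\cS$ and $V$ to $\cM^+$, and let $\fc^+$ be the resulting cone cycle. By Lemma \ref{lem:smooth-bc}, $\fc^+$ restricts to $\fc_V\times\Gm$ over $t\ne0$. By the definition of the Gysin map, the intersection of $\fc^+$ with $\{t=0\}$ is therefore the pullback of $i^![\fc_V]$ along $N\to\cM'$. By Proposition \ref{prop:divisor} and Lemma \ref{lem:smooth-bc}, it is also the pullback of $[\fc_{V'}]$. Pullback along a vector bundle is injective, so the two classes agree.
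\end{proof}

\subsection{Products and framings}
Given two families $\cZ_i\to\cC_i\to\cM_i$, their disjoint union is a family over $\cM_1\times\cM_2$. Its moduli of sections is the product of the two moduli stacks.

\begin{lemma}\label{lem:product}
We have $[\cS_1\times\cS_2]^{\vir}=[\cS_1]^{\vir}\times[\cS_2]^{\vir}$.
\end{lemma}
\begin{proof}
A product of charts is a chart. Its ring $R_1\hat\otimes R_2$ is flat over each factor, and $V(\fs)=V(\fs_1)\cup V(\fs_2)$. So its main primes are the minimal primes of the rings $D_1\hat\otimes D_2$, where $D_i=R_i/\fp_i$ and $\fp_i$ is main. These rings are equidimensional and generically reduced by Lemma \ref{lem:main-dim}, since $\chi$ is additive. Finally, $\gr(D_1\hat\otimes D_2)=\gr D_1\otimes\gr D_2$.
\end{proof}

We will treat an incidence condition as a change of base, using the following construction.

\begin{construction}\label{const:frame}
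Let $\tilde\cC\to\cM$ be a family of twisted curves, and let $\tilde\Sigma$ be a union of disjoint sections in its smooth, non-stacky locus. Suppose that $\cC$ is obtained by gluing some of these sections in pairs (possibly none). Let $\Sigma\subset\cC$ be the image of $\tilde\Sigma$.

Let $\cM^\Sigma\to\cM$ be the smooth stack of \emph{framings}, that is, sections of $\cZ^{\sm}$ over $\Sigma$. Pull $\cZ$ back to $\tilde\cC\times_\cM\cM^\Sigma$, and let $\cZ^\Sigma$ be its dilatation (affine blow-up) along the universal framing in the divisor over $\tilde\Sigma$. If $w$ is an equation of $\tilde\Sigma$ and $x_1,\dots,x_r$ are \'etale fiber coordinates vanishing on the framing, this adjoins the functions $x_i/w$. So $\cZ^\Sigma$ is smooth along $\tilde\Sigma$ and unchanged elsewhere.

Sections of $\cZ^\Sigma$ over $\tilde\cC$ are the same as sections of $\cZ$ over $\cC$ that extend the framing. If all sections in $\cS$ send $\Sigma$ to $\cZ^{\sm}$, then $\cS$ is thus also an open substack of the moduli of sections of $\cZ^\Sigma$. Its new obstruction sheaf $\Ob^\Sigma=R^1p_*(I_\Sigma\otimes f^*T)$ surjects onto $\Ob$.
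\end{construction}

\begin{lemma}\label{lem:frame}
The framed and unframed descriptions of $\cS$ give the same virtual class.
\end{lemma}
\begin{proof}
Choose a perturbation of $Z$ whose $P_i$ and $U_i$ lie over the complement of $\Sigma$. The proof of Lemma \ref{lem:exist} lets us arrange that the classes of the $f^*\xi_j$ generate $\Ob^\Sigma$ near a given point. This perturbation pulls back to a perturbation of the framed target, and the two moduli spaces of perturbed sections agree near that point. We obtain charts for both problems with the same $R$, $b$ and $\fs$, and with compatible maps $\kappa$. So if $V$ surjects onto $\Ob^\Sigma$, the two cycles $\fc_V$ coincide.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:gw}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from the local definition of $\fc_V$ and Lemmas \ref{lem:smooth-bc} and \ref{lem:product}. Part (2) is Proposition \ref{prop:BF}. In part (3) we have $\Ob=0$, so we can use charts with $m=0$. Then $R=A$, and the main primes are the components that meet $\cS^{\sm}$. Part (4) consists of Propositions \ref{prop:divisor} and \ref{prop:basechange}.
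\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gw}]
Take $\cM$ to be the stack $\fM_{g,n}$ of prestable curves and $\cZ=X\times\cC$. The stack $\Mbar_{g,n}(X,d)$ is closed in $\Mbar_{g,n}(\PP^N,d)$, so it is a quasi-projective quotient. Theorem \ref{thm:main} and Proposition \ref{prop:dimension} give the first two statements.

For a family, take $\cM=\fM_{g,n}\times B$ and let $t$ be a local coordinate on $B$. Local triviality implies that $\partial/\partial t$ lifts locally to $\cX$. So this field is equisingular, with $C^\circ=C$. By Proposition \ref{prop:divisor}, the virtual classes of the fibers are the Gysin restrictions of a single class on a stack proper over $B$. Hence the integrals are constant.
\end{proof}

\section{Wall-crossing for quasimaps}\label{sec:qmap}

\subsection{Background and the gluing axiom}
We use the notation of Section \ref{sec:intro-qmap}. A \emph{quasimap} is a map from a pointed prestable curve to $[W/G]$ that leaves $X$ at finitely many points, none of them a node or a marking. These are its \emph{base points}. The character $\theta$ gives a line bundle $L$ on the curve with $N+1$ sections. The \emph{degree} of the quasimap is $\deg L$, and the \emph{length} of a base point is the common vanishing order of these sections.

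Let $\fQ_{g,n}(W,d)$ be the stack of quasimaps of degree $d$ for which $\omega^{\log}\otimes L^3$ is ample. It is open in $\Sec_\cM(\cZ/\cC)$, where $\cM$ is the smooth stack of pointed prestable curves with a $G$-bundle $P$ and $\cZ=P\times^GW$. Since $W^s$ is smooth, we are in Situation \ref{sit:constant}, with $\cC^\flat$ the complement of the nodes and markings. A \emph{tail} is a smooth rational component with exactly one special point. For $2g-2+n\ge0$, the stack $Q_{g,n}(W,d)$ is the open substack where there are no tails.

\begin{lemma}\label{lem:iota}
The map $\iota:\fQ_{g,n}(W,d)\to\fQ_{g,n}(Y,d)$ is proper and representable, and both stacks are quasi-projective quotients.
\end{lemma}
\begin{proof}
For any character $\chi$ and large $k$, the points of $W^s$ are semistable for $k\theta\pm\chi$. A quasimap has nonnegative degree on these characters, so $d$ bounds the degree of $P$ on $\chi$. By \cite[\S\S3--4]{CKM14}, the stack $Q_{g,n}(W,d)$ is therefore proper; that result has no lci hypothesis.

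The maps that forget extra markings, without changing the curve, give a smooth cover of $\fQ_{g,n}(Y,d)$ by open substacks of the stacks $Q_{g,n+l}(Y,d)$. Over these, $\iota$ is a restriction of the proper map $Q_{g,n+l}(W,d)\to Q_{g,n+l}(Y,d)$. It is representable because $G$ acts freely on $W^s$.

Both stacks are now of finite type, and their curves are polarized by $\omega^{\log}\otimes L^3$. The usual Hilbert and Quot scheme constructions present them as quasi-projective quotients.
\end{proof}

Consider a connected graph with $k$ edges whose vertices $v$ have types $(g_v,n_v)$. It defines a finite unramified gluing map $\gl:\prod_v\fM_{g_v,n_v}\to\fM_{g,n}$. Let $\Delta:X^k\to(X\times X)^k$ be the diagonal.

\begin{proposition}\label{prop:gluing}
We have
\[
\gl^![\fQ_{g,n}(W,d)]^{\vir}=\sum_{\sum d_v=d}\Delta^!\prod_v[\fQ_{g_v,n_v}(W,d_v)]^{\vir}.
\]
\end{proposition}
\begin{proof}
Let $\cM_1$ be the stack of $G$-bundles on the glued curves, and let $\cM_2$ be the stack of $G$-bundles on the unglued curves. By Proposition \ref{prop:basechange}, the left side is the virtual class of the moduli of sections over $\cM_1$. By Lemma \ref{lem:product}, the sum of products on the right is the virtual class of the moduli of sections over $\cM_2$.

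Frame the first problem at the $k$ nodes and the second at their $2k$ preimages, allowing only framings in the stable locus. By Lemma \ref{lem:frame}, neither class changes. The framings define a smooth map $\cM_2^\Sigma\to(X\times X)^k$. If two framings have the same image in $X$, there is a unique identification of the two fibers of $P$ that matches them. So the preimage of $\Delta$ is $\cM_1^\Sigma$, and the second framed target restricts there to the first. The framed problems are still in Situation \ref{sit:constant}. Apply Proposition \ref{prop:basechange} to $\cM_1^\Sigma\subset\cM_2^\Sigma$.
\end{proof}

\subsection{Integration over tails}
Fix $e\ge1$. Let $\fT(W)\subset\fQ_{0,1}(W,e)$ be the open substack where the curve is smooth, and put $\fT=\fT(Y)$. Place the marking at $\infty\in\PP^1$. A point of $\fT$ is then a polynomial
\[
v_0w^e+v_1w^{e-1}+\dots+v_e,\qquad v_j\in\CC^{N+1},\quad[v_0]\in X,
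\]
with values in $Y$, up to scalars and affine changes of $w$. All polynomials of this form, up to scalars, make a vector bundle $\cE$ over $X$. So $\fT$ is a closed substack of $\fV=[\cE/(\mathbb G_a\rtimes\Gm)]$.

Let $F\simeq X\times B\Gm$ be the closed substack of polynomials $v_0(w-a)^e$. These are the tails with a base point of length $e$. Put $\fT^+=\fT\setminus F$. Let $z$ be the cotangent class at $\infty$ and let $H$ be the hyperplane class. The $\Gm$-equivariant Euler class of $\cE$ is
\[
\eu(z)=\prod_{j=1}^e(H+jz)^{N+1},
\]
which is invertible in $A^*(X)[z^{\pm1}]$.

Let $B$ be a quotient stack with a map $\ev:B\to X$ and a divisor class $\psi$. By homotopy invariance, flat pullback identifies $A_*(B\times_X\fV)$ with $A_*(B)[z]$. For $\beta\in A_*(B\times_X\fT)$, let $P_\beta(z)$ be its image in this group, and define
\[
\int\beta=\frac{P_\beta(z)}{\eu(z)}\in A_*(B)[z^{\pm1}],\qquad
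\rho(\beta)=\Big[z\int\beta\Big]_+\Big|_{z=-\psi}\in A_*(B).
\]
Here $[\,\cdot\,]_+$ discards the negative powers of $z$. Counting $z$ as a divisor class, $\int$ raises dimension by two and $\rho$ raises it by one. Both commute with proper pushforward and flat pullback in $B$. Taking $B=X$, we set
\begin{equation}\label{eq:mu}
\tau_e=\iota_*[\fT(W)]^{\vir},\qquad\mu_e(z)=\Big[z\int\tau_e\Big]_+ .
\end{equation}

\begin{lemma}\label{lem:rho}
Let $\gamma\in A_*(B)$ and $\beta\in A_*(B\times_X\fT)$.
\begin{enumerate}
\item We have $\rho(\Delta^!(\gamma\times\tau_e))=\ev^*\mu_e(-\psi)\cap\gamma$.
\item If $\beta$ is the flat pullback of $\gamma$ to $B\times_XF$, then $\rho(\beta)=\gamma$.
\item The projection $\pi:B\times_X\fT^+\to B$ is proper. If $B$ is Deligne--Mumford, then $\rho((z+\psi)\beta)=\pi_*(\beta|_{B\times_X\fT^+})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the class in (1), the polynomial $P$ is $\ev^*P_{\tau_e}(z)\cap\gamma$. This proves (1).

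For (2) and (3) we may replace $\fT$ by $\fV$. We may also pull back along the affine bundle over $X$ of splittings of $\OO\to\OO(1)^{N+1}$. A unique translation of $w$ then moves $v_1$ into the chosen complement of $v_0$. So $\fV$ becomes $[\cE'/\Gm]$, where $\cE'$ is a vector bundle with positive weights and Euler class $\eu(z)/z$, and $F$ becomes its zero section. In (2) this gives $\int\beta=\gamma/z$, as required.

The complement of $F$ is a weighted projective bundle, so $\pi$ is proper. The pushforward formula for such a bundle says that $\pi_*\beta$ is the coefficient $h_{-1}$ of $z^{-1}$ in $h=P_\beta(z)/(\eu(z)/z)=z\int\beta$. Now put $z=-\psi$ in the identity $[(z+\psi)h]_+=(z+\psi)[h]_++h_{-1}$.
\end{proof}

\subsection{An identity on the wall}
Fix $g$ and $e$, and assume $2g-2+n\ge0$. In this subsection the target is $Y$, and no virtual classes appear. Let $\fQ_n(d)\subset\fQ_{g,n}(Y,d)$ be the open substack of \emph{semistable} quasimaps: those whose base points have length at most $e$ and whose tails have degree at least $e$. It has two open substacks:
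\[
Q^e_n(d)=\{\text{no tail of degree }e\},\qquad Q^{e-1}_n(d)=\{\text{no base point of length }e\}.
\]
These are the proper Deligne--Mumford stacks of $\epsilon$-stable quasimaps on the two sides of the wall $\epsilon=1/e$ \cite{Tod11,CKM14}. As in \cite{CFK20}, there are morphisms
\[
c:\fQ_n(d)\to Q^e_n(d),\qquad b_k:Q^e_{n+k}(d-ke)\to Q^e_n(d).
\]
The first contracts each tail of degree $e$ to a base point of length $e$; in families, one twists $L$ by $e$ times the divisor of these tails and descends. The second turns the last $k$ markings into base points of length $e$.

In the smooth stack of curves with a line bundle satisfying our degree conditions, the curves with a tail of degree $e$ form a normal crossings divisor. Labeling $k$ distinct branches of it gives a finite map
\[
\gl_k:\fD_k=\fQ_{n+k}(d-ke)\times_{X^k}\fT^k\longrightarrow\fQ_n(d)
\]
with a Gysin pullback $\gl_k^!$. The normal bundle of the $a$th branch has first Chern class $-z_a-\psi_{n+a}$. By semistability, an unmarked rational tree of degree $e$ attached at one node is irreducible. So $\fD_k$ is open and closed in the base change of a gluing map of prestable curves.

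Put $\fD_k^+=Q^{e-1}_{n+k}(d-ke)\times_{X^k}\fT^k$. Applying $\rho$ to the $a$th tail with $\psi=\psi_{n+a}$, for each $a$ in any order, gives $\rho_k:A_*(\fD_k^+)\to A_*(Q^{e-1}_{n+k}(d-ke))$. We apply $\rho_k$ to classes on $\fD_k$ by first restricting them. For $\alpha\in A_*(\fQ_n(d))$, set
\[
\Phi_k(\alpha)=b_{k*}c_*\rho_k(\gl_k^!\alpha)\in A_*(Q^e_n(d)).
\]

\begin{proposition}\label{prop:identity}
For every $\alpha\in A_*(\fQ_n(d))$ we have
\begin{equation}\label{eq:identity}
\alpha|_{Q^e_n(d)}=\sum_{k\ge0}\frac1{k!}\Phi_k(\alpha).
\end{equation}
\end{proposition}

We argue by induction on $d$. If $d<e$, the three stacks coincide and only the term $k=0$ occurs. For $d\ge e$ we check \eqref{eq:identity} on three kinds of classes, and then show that these generate.

\begin{claim}[Step 1]
Equation \eqref{eq:identity} holds for $\alpha=\gl_{1*}\beta$ with $\beta\in A_*(\fD_1)$.
\end{claim}
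\begin{proof}
The left side is zero. For $k\ge1$, let $\beta_k\in A_*(\fD_k)$ be the Gysin pullback of $\beta$ along the map that remembers only the last label. Put
\[
u_k=b_{k*}c_*\rho_k\big((z_k+\psi_{n+k})\beta_k\big).
\]
The fiber product of $\gl_k$ and $\gl_1$ consists of $k$ copies of $\fD_k$, where the tail chosen by $\gl_1$ is one of the labeled tails, and one copy of $\fD_{k+1}$. By the excess intersection formula and symmetry, each copy of $\fD_k$ contributes $-u_k$ to $\Phi_k(\alpha)$.

Over $\fD_k^+$, the map from $\fD_{k+1}$ is a base change of the gluing map
\[
h:Q^{e-1}_{n+k+1}(d-ke-e)\times_X\fT^+\longrightarrow Q^{e-1}_{n+k}(d-ke).
\]
This map preserves the first $n+k$ evaluation maps and cotangent lines, and $b_k\circ c\circ h=b_{k+1}\circ c\circ\pi$. By Lemma \ref{lem:rho}(3), the copy of $\fD_{k+1}$ contributes $u_{k+1}$. The right side of \eqref{eq:identity} is thus the finite telescoping sum $\sum_k(u_{k+1}-ku_k)/k!$, which is zero.
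\end{proof}

Let $\fB$ be the stack of semistable quasimaps together with a point $x$ such that the sections vanish on the divisor $ex$. It is closed in the universal curve, so the map $j:\fB\to\fQ_n(d)$ is finite. Divide the sections by $ex$ and mark $x$. The result is an object of $\fQ_{n+1}(d-e)$, possibly expanded by one rational component of degree zero at its last marking. The expansion occurs exactly when $x$ lies on a tail of degree $e$.

The stack of such expansions is $[\bA^1/\Gm]$, with coordinate the smoothing parameter of the new node. Hence $\fB\simeq\fQ_{n+1}(d-e)\times[\bA^1/\Gm]$, and the expanded divisor is $\fQ_{n+1}(d-e)\times_XF$. Let $q$ be the first projection.

\begin{claim}[Step 2]
Equation \eqref{eq:identity} holds for $\alpha=j_*q^*\gamma$ with $\gamma\in A_*(\fQ_{n+1}(d-e))$.
\end{claim}
\begin{proof}
Over $Q^e_n(d)$ the map $j$ is $b_1$. So the left side is $b_{1*}(\gamma|_{Q^e_{n+1}(d-e)})$.

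Over $\fD_k^+$, every base point of length $e$ lies on a labeled tail. Thus $\fB\times_{\fQ_n(d)}\fD_k^+$ is a disjoint union of $k$ pieces, each obtained from $\fD_k^+$ by replacing one factor $\fT$ with $F$. On each piece, $\gl_k^!q^*\gamma$ is the flat pullback of $\gl_{k-1}^!\gamma$. Lemma \ref{lem:rho}(2) gives $\Phi_k(\alpha)=k\,b_{1*}\Phi_{k-1}(\gamma)$, and $\Phi_0(\alpha)=0$. The claim follows from the induction hypothesis for $\gamma$.
\end{proof}

\begin{claim}[Step 3]
Let $\Gamma\subset Q^e_n(d)$ be an integral closed substack not contained in the image of $b_1$, and let $\overline\Gamma$ be its closure in $\fQ_n(d)$. Then \eqref{eq:identity} holds for $\alpha=[\overline\Gamma]$.
\end{claim}
\begin{proof}
The generic point of $\Gamma$ lies in $Q^e_n(d)\cap Q^{e-1}_n(d)$, where $c$ is the identity. So $\Phi_0(\alpha)=[\Gamma]$. We have $\overline\Gamma\subset c^{-1}(\Gamma)$, and the operations defining $\Phi_k$ respect supports over $Q^e_n(d)$. For $k\ge1$, the class $\Phi_k(\alpha)$ is therefore pushed forward from the intersection of $\Gamma$ with the image of $b_1$. It has dimension $\dim\Gamma$, while this intersection has smaller dimension. Hence it vanishes.
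\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:identity}]
Write $\alpha|_{Q^e_n(d)}$ as a linear combination of integral closed substacks. Those in the image of the finite map $b_1$ are restrictions of classes from Step 2. The others are restrictions of classes from Step 3. After subtracting these classes, $\alpha$ vanishes on $Q^e_n(d)$. By excision it then comes from the complement, which is the image of the finite map $\gl_1$. Since our coefficients are rational, $\alpha$ is a class from Step 1.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:qmap} and Corollary \ref{cor:fano}}

\begin{proof}[Proof of Theorem \ref{thm:qmap}]
The classes exist by Theorem \ref{thm:main} and Lemma \ref{lem:iota}. Restricting Proposition \ref{prop:gluing} to curves without tails gives the gluing axiom.

Let $\alpha^e_n(d)$ be the restriction of $\iota_*[\fQ_{g,n}(W,d)]^{\vir}$ to $Q^e_n(d)$, and let $\alpha$ be its restriction to $\fQ_n(d)$. By Proposition \ref{prop:gluing}, the restriction of $\gl_k^!\alpha$ to $\fD_k^+$ is $\Delta^!(\alpha^{e-1}_{n+k}(d-ke)\times\tau_e^{\times k})$. So Proposition \ref{prop:identity} and Lemma \ref{lem:rho}(1) give
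\begin{equation}\label{eq:one-wall}
\alpha^e_n(d)=\sum_{k\ge0}\frac1{k!}\,b_{k*}c_*\Big(\prod_{a=1}^k\ev_{n+a}^*\mu_e(-\psi_{n+a})\cap\alpha^{e-1}_{n+k}(d-ke)\Big).
\end{equation}

For $e=d$, the left side is $\iota_*[Q_{g,n}(W,d)]^{\vir}$. At the other end, $Q^0_n(d)=\Mbar_{g,n}(X,d)$ and $\iota$ is an isomorphism over this stack. By Proposition \ref{prop:BF}, $\alpha^0_n(d)$ is the Behrend--Fantechi class relative to the stack of $G$-bundles. This is the usual Gromov--Witten class \cite[\S7.1]{CKM14}.

Substitute \eqref{eq:one-wall} into itself for $e=d,d-1,\dots,1$. The maps $b_k$ and $c$ preserve the evaluation maps and cotangent lines of the markings that they keep, so the projection formula moves all insertions to the space of stable maps. A term with $k_e$ extra markings of weight $e$ has coefficient $\prod_e1/k_e!$. Summing $1/k!$ over the orderings of these weights, where $k=\sum k_e$, gives the same coefficient.
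\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
Take $W=Y$. Away from the vertex, $\cZ$ is a $\Gm$-torsor over $X\times\cC$ on which the pullbacks of $\OO_X(1)$ and $L$ agree. So $\det\Omega\simeq L^{-\nu}$ there. If the vertex is smooth, this isomorphism extends across it.

Apply Proposition \ref{prop:dimension} with $K=L^{-\nu}$. The stack of one-pointed rational curves with a line bundle has dimension $-3$, so $\tau_e$ has dimension $\dim X+\nu e-2$. Hence $\mu_e(z)\in A^*(X)[z]$ is homogeneous of degree $1-\nu e$. This is negative, so $\mu_e=0$, and only the term $k=0$ survives in Theorem \ref{thm:qmap}.
\end{proof}

\appendix
\section{Descent from charts}\label{app:descent}

\subsection{Cycles on presentations of the obstruction sheaf}
A \emph{presentation} over a smooth $\cS$-scheme is a vector bundle with a surjection to $\Ob$. A \emph{projection} is a surjection of vector bundles over $\Ob$. Over an affine scheme, the direct sum of two presentations has a projection to each summand, because the map from either one to $\Ob$ lifts to the other.

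Let $\mathsf F$ be $Z_*$ or $W_*$. Consider a class of charts that is defined by a condition on $(M,S)$, is stable under base change, and covers $\cS$.

\begin{lemma}\label{lem:descent}
Suppose that each chart in the class is assigned an element $\fc\in\mathsf F(\bA^m_S)$. Suppose that these are compatible with base change, and that $\fc'=\ell^*\fc$ for every enlargement and every retraction $\ell$. Then they extend uniquely to elements $\fc_E\in\mathsf F(E)$, one for each presentation $E$, compatible with projections and smooth pullback. In particular, they descend to every vector bundle on $\cS$ that surjects onto $\Ob$.
\end{lemma}
\begin{proof}
Since $\mathsf F$ satisfies smooth descent, we may work locally. Fix a chart and a surjection $K:\OO_S^k\to\ker(\OO_S^m\to\Ob)$. Enlarge the chart by $k$ zero vector fields. Both $(x,y)\mapsto x$ and $(x,y)\mapsto x+Ky$ are then retractions, so they pull $\fc$ back to the same element.

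We claim that any two projections $\ell_1,\ell_2:E\to\OO_S^m$ satisfy $\ell_1^*\fc=\ell_2^*\fc$. Write $\ell_2=\ell_1+K\phi$. On $E\oplus\OO_S^k$, the maps $\ell_i(x)$ and $\ell_i(x)+Ky$ give the same pullback of $\fc$ for each $i$, by the first paragraph. The automorphism $(x,y)\mapsto(x,y+\phi x)$ fixes the map $\ell_1(x)$ and turns $\ell_1(x)+Ky$ into $\ell_2(x)+Ky$. So all four pullbacks agree, which proves the claim.

Thus a chart defines $\fc_E$ for every $E$ that admits a projection to $\OO_S^m$, compatibly with projections. For a general $E$, put $E'=E\oplus\OO_S^m$ and choose a projection $E'\to E$. The two maps $E'\times_EE'\to E'$ are projections, so $\fc_{E'}$ descends to an element $\fc_E$. Pulling back to fiber products shows that $\fc_E$ is independent of the choices and compatible with all projections.

It remains to compare the systems defined by two charts near a common point. After base change, the charts have the same $M$ and $S$. By Lemma \ref{lem:exist}, there is locally a third chart whose sections $P_i$ are disjoint from those of both. Each of the two charts has a common enlargement with the third, obtained by taking the union of the perturbations. By hypothesis, an enlargement does not change the system. Hence the two systems agree.
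\end{proof}

\end{document}
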